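\documentclass[12pt]{article}
\usepackage{amssymb, amsmath, amsthm}

\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\fp}{{\bf F}_p}
\newcommand{\leg}[2]{\Bigl(\frac{#1}{#2}\Bigr)}
\DeclareMathOperator{\Gal}{Gal}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Cup products and the Euclidean algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof of R.\ Sharifi's theorem that the cup product pairing on the $p$-units of $\Q(\mu_p)$ is surjective for every odd prime $p < 1000$. It uses no modular forms, no Iwasawa theory, and no computation beyond the classical tables of irregular primes. The Euclidean algorithm shows that, for a prime $\ell \equiv 1 \bmod p$, the element $(\ell-1)\{\ell,1-\zeta_p\}$ of $K_2$ is a sum of symbols of cyclotomic units. Tame symbols identify this element with an explicit combination of the ideal classes above $\ell$, and one concludes by varying $\ell$. In a final section, we extend the method to show that the values of the pairing generate the minus part of the class group modulo $p$ for every odd prime $p$, as conjectured by W.\ McCallum and Sharifi.
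\end{abstract}

\section{Introduction}

Let $p$ be an odd prime, let $F = \Q(\mu_p)$, and let $\mc{G}$ be the Galois group of the largest pro-$p$ extension of $F$ that is unramified away from $p$. This paper concerns the cup product
$$
	H^1(\mc{G},\mu_p) \otimes H^1(\mc{G},\mu_p) \to H^2(\mc{G},\mu_p^{\otimes 2}).
$$
Its target is $A_F \otimes \mu_p$, for $A_F$ the Sylow $p$-subgroup of the class group of $F$. Restricting to the Kummer classes of the group $\mc{E}_F$ of $p$-units, one obtains an alternating pairing
$$
	(\,\cdot\, , \,\cdot\,) \colon \mc{E}_F \times \mc{E}_F \to A_F \otimes \mu_p.
$$
Write $A_F^-$ for the part of $A_F$ on which complex conjugation acts by $-1$, so that Vandiver's conjecture for $p$ is the equality $A_F = A_F^-$. The following was proposed by W.\ McCallum and R.\ Sharifi \cite[Conjecture 5.3]{mcs} under Vandiver's conjecture, and in \cite[Conjecture 1.1]{sharifi} in general.

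\begin{conjecture}[McCallum-Sharifi] \label{conj}
	The projections of the values of $(\,\cdot\, , \,\cdot\,)$ to $A_F^- \otimes \mu_p$ generate that group.
\end{conjecture}

The case $p = 37$ was settled in \cite{mcs} by a computation in a number field of degree $37$. Our aim is to give a simple proof of the main result of \cite{sharifi}.

\begin{theorem}[Sharifi] \label{main}
	If $p < 1000$, then every element of $A_F \otimes \mu_p$ has the form $(u,w)$ with $u, w \in \mc{E}_F$.
\end{theorem}

Sharifi's proof uses M.\ Ohta's Galois representation over Hida's Hecke algebra to relate pairing with $p$ to the image of $U_p-1$ in the Eisenstein ideal modulo its square. It ends with a modular symbol computation for each irregular pair. A second approach comes from the work of T.\ Fukaya and K.\ Kato \cite{fk}, which gives generation when, for instance, the relevant $\lambda$-invariants equal $1$. It rests on Hida theory, Beilinson-Kato elements, and an explicit reciprocity law. We refer to \cite{survey} for a recent account of the subject.

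We shall deduce Theorem \ref{main} from the next statement. Fix a primitive $p$th root of unity $\zeta$, and let $\mc{C} \subseteq \mc{E}_F$ be the group generated by the conjugates of $1-\zeta$. Let $r$ be the index of irregularity of $p$, i.e., the number of even $i$ with $2 \le i \le p-3$ such that $p$ divides the Bernoulli number $B_i$.

\begin{theorem} \label{vandiver}
	Suppose that $p$ satisfies Vandiver's conjecture. Then the values $(u,w)$ with $u, w \in \mc{C}$ generate $A_F \otimes \mu_p$. If moreover $r \le 3$, then $(\,\cdot\, , \,\cdot\,)$ is surjective.
\end{theorem}

Let us describe the proof. By work of J.\ Tate, we may replace cup products by Steinberg symbols in $\mc{K}/p\mc{K}$, where $\mc{K} = K_2(\Z[\zeta,1/p]) \subset K_2(F)$. For a prime $\ell \equiv 1 \bmod p$ and $u \in \mc{C}$, consider
$$
	(\ell-1)\{\ell,u\} \in \mc{K}.
$$
This element is divisible by $p$ in $K_2(F)$, but it need not be so in $\mc{K}$. Its class in $\mc{K}/p\mc{K}$ is the sum of the ideal classes of the primes $\lambda$ above $\ell$, each weighted by the $p$th power residue symbol of $u$ at $\lambda$. The Chebotarev density theorem shows that such classes generate, under Vandiver's conjecture. The key observation is that $(\ell-1)\{\ell,u\}$ is also a sum of symbols of cyclotomic units. One finds these symbols by running the Euclidean algorithm on the pairs $(\ell,j)$ with $0 < j < \ell$.

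Section \ref{prelim} collects the standard facts that we need, Section \ref{euclid} proves the key observation, and Section \ref{surj} completes the proofs of Theorems \ref{main} and \ref{vandiver}. No result of \cite{sharifi} is used. We do not recover the additional information obtained there that the first argument of the pairing may be taken to be $p$. On the other hand, the method is not tied to Vandiver's conjecture. In Section \ref{general}, which is not needed for Theorem \ref{main}, we prove the following.

\begin{theorem} \label{all}
	Conjecture \ref{conj} holds for every odd prime $p$. In fact, the group generated by the $(u,w)$ with $u, w \in \mc{C}$ contains $A_F^- \otimes \mu_p$.
\end{theorem}

Several of our ingredients have a history. Sums of symbols along the Euclidean algorithm were used by S.\ Rosset and Tate \cite{rt} to compute transfers in $K_2$. The closest earlier work is that of Sharifi and A.\ Venkatesh \cite{sv}, who prove relations among cyclotomic symbols by checking residues over a function field and then specializing at roots of unity. They use this to show that the map from modular symbols to $K_2$ defined by C.\ Busuioc and Sharifi is Eisenstein away from the level. Our identity is a one-variable relative of their Hecke relation. It was suggested by applying $T_{\ell}-\ell-1$ to the path from $0$ to $\infty$, as in the winding homomorphism of B.\ Mazur \cite{mazur}. Section \ref{general} combines a form of the level compatibility of E.\ Lecouturier and J.\ Wang \cite{lw}, which we prove directly, with F.\ Thaine's use of Hilbert's Theorem 90 \cite{thaine}.

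\section{Preliminaries} \label{prelim}

We begin with some facts about $K_2$, which we write additively. For a field $k$, the group $K_2(k)$ is generated by bimultiplicative symbols $\{a,b\}$, for $a, b \in k^{\times}$, subject to $\{a,1-a\} = 0$. One has $\{a,b\} = -\{b,a\}$. A discrete valuation $v$ on $k$, with residue field $k_v$ and uniformizer $\pi$, gives a tame symbol $\partial_v \colon K_2(k) \to k_v^{\times}$ and a specialization $s_v \colon K_2(k) \to K_2(k_v)$. These are the homomorphisms with
$$
	\partial_v\{a,b\} = (-1)^{v(a)v(b)}\,\overline{b^{v(a)}a^{-v(b)}}, \qquad
	s_v\{a,b\} = \bigl\{\overline{a\pi^{-v(a)}},\overline{b\pi^{-v(b)}}\bigr\},
$$
where the bar denotes reduction \cite[Section 2]{milnor}. Both kill $\{a,b\}$ if $a$ is a unit with residue $1$.

For $k = F(x)$, we write $\partial_P$ for the tame symbol at a monic irreducible polynomial $P$. We write $s_c$, for $c \in F$, and $s_{\infty}$ for the specializations with uniformizers $x-c$ and $1/x$. The latter replaces polynomials by their leading coefficients, and it is the identity on $K_2(F)$. By \cite[Theorem 2.3]{milnor}, the common kernel of the $\partial_P$ is $K_2(F)$. We use this in the following form.

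\begin{theorem}[Milnor] \label{milnor}
	An element of $K_2(F(x))$ is determined by its images under $s_{\infty}$ and all the $\partial_P$.
\end{theorem}

Let $\Delta = \Gal(F/\Q)$. The letter $\lambda$ will always denote a finite prime of $F$ not dividing $p$, and $[\lambda]$ its class in $A_F/pA_F$. The tame symbols give an exact sequence
\begin{equation} \label{loc}
	0 \to \mc{K} \to K_2(F) \to \bigoplus_{\lambda} k_{\lambda}^{\times} \to 0.
\end{equation}
For this sequence and part a below, in which the map is a Chern class of C.\ Soul\'e up to sign, see \cite[Theorem 6.2]{tate} and \cite[Section 3]{mcs}. Part b is \cite[Theorem 6.1]{tate}.

\begin{theorem}[Tate] \label{tate} \
	\begin{enumerate}
		\item[$\mathrm{a.}$] There is a $\Delta$-equivariant isomorphism $\mc{K}/p\mc{K} \to A_F \otimes \mu_p$ that takes $\{u,w\}$ to $(u,w)$ for all $u, w \in \mc{E}_F$.
		\item[$\mathrm{b.}$] The elements of $K_2(F)$ killed by $p$ are the $\{a,\zeta\}$ with $a \in F^{\times}$.
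	\end{enumerate}
\end{theorem}

We recall how Tate obtains elements of $\mc{K}/p\mc{K}$ from ideal classes. We identify $\mu_p$ with the $p$-torsion of each $k_{\lambda}^{\times}$.

\begin{lemma} \label{delta}
	There is a $\Delta$-equivariant isomorphism $\delta \colon A_F \otimes \mu_p \to \mc{K}/p\mc{K}$ such that
	$$
		\delta\Bigl(\sum_{\lambda} [\lambda] \otimes \partial_{\lambda}z\Bigr) = pz \bmod p\mc{K}
	$$
	for every $z \in K_2(F)$ with $\partial_{\lambda}z \in \mu_p$ for all $\lambda$.
\end{lemma}

\begin{proof}
	The Snake Lemma for multiplication by $p$ on \eqref{loc} gives an exact sequence of $\Delta$-modules
	$$
		K_2(F)[p] \to \bigoplus_{\lambda} \mu_p \to \mc{K}/p\mc{K},
	$$
	in which the second map takes $(\partial_{\lambda}z)_{\lambda}$ to $pz$. We have $\partial_{\lambda}\{a,\zeta\} = \zeta^{v_{\lambda}(a)}$, and the prime above $p$ is principal. By Theorem \ref{tate}b, the cokernel of the first map is therefore $A_F \otimes \mu_p$. This yields an injection $\delta$, whose source and target have the same order by Theorem \ref{tate}a.
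\end{proof}

Let $\mc{S}$ be the subgroup of $\mc{K}$ generated by the $\{u,w\}$ with $u, w \in \mc{C}$, and set
$$
	W = \delta^{-1}\bigl((\mc{S}+p\mc{K})/p\mc{K}\bigr) \subseteq A_F \otimes \mu_p.
$$
Let $\omega \colon \Delta \to \fp^{\times}$ give the action on $\mu_p$. For an $\fp[\Delta]$-module $M$, let $M^{(i)}$ be the $\omega^i$-eigenspace, which is the image of the idempotent
$$
	\epsilon_i = -\sum_{\sigma \in \Delta} \omega(\sigma)^{-i}\sigma.
$$
The composite of $\delta$ with the map of Theorem \ref{tate}a is a $\Delta$-automorphism of $A_F \otimes \mu_p$ that carries $W$ onto the span of $(\mc{C},\mc{C})$. Hence this span contains a given eigenspace if and only if $W$ does.

Finally, call $\lambda$ {\em split} if it lies over a prime $\ell \equiv 1 \bmod p$. For such $\lambda$ and $u \in \mc{E}_F$, let $\leg{u}{\lambda} \in \mu_p$ be the residue of $u^{(\ell-1)/p}$.

\begin{lemma} \label{cheb}
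	Suppose that neither of $u, w \in \mc{E}_F$ is a $p$th power. Then $A_F/pA_F$ is generated by the classes of the split primes $\lambda$ with $\leg{u}{\lambda} \neq 1$ and $\leg{w}{\lambda} \neq 1$.
\end{lemma}

\begin{proof}
	Let $H/F$ be the class field of $A_F/pA_F$, and let $G$ be the $\fp$-vector space $\Gal(H(u^{1/p},w^{1/p})/F)$. The stabilizers of $u^{1/p}$ and $w^{1/p}$ are hyperplanes in $G$. More than $(1-2/p)|G| \ge |G|/p$ elements lie in neither, so these elements span $G$. By the Chebotarev density theorem, each is the Frobenius of a prime $\lambda$ of degree one, which is then of the stated kind. Now restrict to $H$.
\end{proof}

\section{The Euclidean algorithm} \label{euclid}

In this section, we prove an identity in $K_2(F(x))$ and specialize it at $p$th roots of unity.

Let $f_0, f_1 \in F[x]$ be nonzero and coprime. For $i \ge 1$, and so long as $f_i$ is nonconstant, let $f_{i+1}$ be the remainder of $f_{i-1}$ on division by $f_i$. The process stops at a nonzero constant $f_n$, and we set
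$$
	\Theta(f_0,f_1) = \sum_{i=0}^{n-1} \{f_i,f_{i+1}\} \in K_2(F(x)).
$$

\begin{lemma} \label{theta} \
	\begin{enumerate}
		\item[$\mathrm{a.}$] The tame symbol $\partial_P \Theta(f_0,f_1)$ is the residue of $f_1^{v_P(f_0)}$. In particular, it is trivial if $P \nmid f_0$.
		\item[$\mathrm{b.}$] If $f_0(c) \neq 0$, then $s_c \Theta(f_0,f_1)$ is the sum of the $\{f_i(c),f_{i+1}(c)\}$ over those $i$ for which both entries are nonzero.
	\end{enumerate}
\end{lemma}

\begin{proof}
	Fix $P$, taking $P = x-c$ for part b. Consecutive $f_i$ are coprime. Thus, if $P$ divides $f_i$ with $i \ge 1$, then $i < n$, and $f_{i-1}$ and $f_{i+1}$ are units at $P$ with the same residue. The two terms containing $f_i$ add up to
	$$
		\{f_{i-1},f_i\} + \{f_i,f_{i+1}\} = \{f_{i-1}/f_{i+1},f_i\},
	$$
	which is killed by both the tame symbol and the specialization at $P$. These pairs of terms are disjoint. Once they are removed, every remaining term is a symbol of two units at $P$, except for $\{f_0,f_1\}$ when $P \mid f_0$. Both parts follow.
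\end{proof}

For $m \ge 1$, let
$$
	g_m = \frac{x^m-1}{x-1} = 1 + x + \cdots + x^{m-1}.
$$
If $m \equiv e \bmod d$ with $0 < e < d$, then the remainder of $g_m$ on division by $g_d$ is $g_e$. So, for coprime $m$ and $d$, all of the entries of the symbols in $\Theta(g_m,g_d)$ are of the form $g_e$.

\begin{proposition} \label{identity}
	For every odd prime $\ell$, we have
	$$
		\sum_{j=1}^{\ell-1} \Theta(g_{\ell},g_j) = \{g_{\ell},\ell\} - (\ell-1)\{g_{\ell}/\ell,\,x-1\}.
	$$
\end{proposition}

\begin{proof}
	We apply Theorem \ref{milnor}. Every symbol on either side has a monic entry, so $s_{\infty}$ kills both sides. Suppose that $P \nmid g_{\ell}$. Then $\partial_P$ is trivial on the left by Lemma \ref{theta}a. On the right, only $P = x-1$ is in question, and there $g_{\ell}/\ell$ has residue $1$. Finally, suppose that $P \mid g_{\ell}$. Then $v_P(g_{\ell}) = 1$, and the residue $\xi$ of $x$ is a primitive $\ell$th root of unity. By Lemma \ref{theta}a, the tame symbol of the left-hand side is
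	$$
		\prod_{j=1}^{\ell-1} \frac{1-\xi^j}{1-\xi} = \frac{\ell}{(\xi-1)^{\ell-1}},
	$$
	and this is also the tame symbol of the right-hand side.
\end{proof}

\begin{corollary} \label{key}
	If $\ell \equiv 1 \bmod p$ is prime and $u \in \mc{C}$, then $(\ell-1)\{\ell,u\} \in \mc{S}$.
\end{corollary}

\begin{proof}
	We may assume that $u = 1-c$ with $c$ a primitive $p$th root of unity. Note that $g_{\ell}(c) = 1$, and apply $s_c$ to Proposition \ref{identity}. Each $g_e(c) = (1-c^e)/(1-c)$ is either zero or in $\mc{C}$, so the left-hand side is taken into $\mc{S}$ by Lemma \ref{theta}b. Since $\ell-1$ is even, the right-hand side is taken to
	$$
		\{1,\ell\} - (\ell-1)\{1/\ell,c-1\} = (\ell-1)\{\ell,1-c\},
	$$
	as desired.
\end{proof}

\section{Surjectivity of the pairing} \label{surj}

In this section, we translate Corollary \ref{key} into a statement on ideal classes and prove Theorems \ref{main} and \ref{vandiver}.

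Let $J$ be the set of even $i \in \Z/(p-1)\Z$ for which the image of $\mc{C}$ in $\mc{E}_F/\mc{E}_F^p$ has nontrivial $\omega^i$-eigenspace. For each $i \in J$, fix $u_i \in \mc{C}$ representing a nontrivial element of that eigenspace. For split $\lambda$ and $\sigma \in \Delta$, the equality $\leg{u_i}{\sigma\lambda} = \sigma\leg{\sigma^{-1}u_i}{\lambda}$ gives
\begin{equation} \label{conjugate}
	[\sigma\lambda] \otimes \leg{u_i}{\sigma\lambda} = \omega(\sigma)^{-i}\sigma\Bigl([\lambda] \otimes \leg{u_i}{\lambda}\Bigr).
\end{equation}

\begin{proposition} \label{eigen}
	If $i \in J$, then $W$ contains $(A_F \otimes \mu_p)^{(i)}$.
\end{proposition}

\begin{proof}
	Let $\lambda$ be a split prime, lying over $\ell$, and set
	$$
		z = \frac{\ell-1}{p}\{\ell,u_i\}.
	$$
	The tame symbol of $z$ at $\sigma\lambda$ is $\leg{u_i}{\sigma\lambda}$, and its tame symbols away from $\ell p$ are trivial. By Corollary \ref{key}, we have $pz \in \mc{S}$. Lemma \ref{delta} and \eqref{conjugate} then show that $W$ contains
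	$$
		\sum_{\sigma \in \Delta} [\sigma\lambda] \otimes \leg{u_i}{\sigma\lambda} = -\epsilon_i\Bigl([\lambda] \otimes \leg{u_i}{\lambda}\Bigr).
	$$
	By Lemma \ref{cheb} with $u = w = u_i$, the elements $[\lambda] \otimes \leg{u_i}{\lambda}$ generate $A_F \otimes \mu_p$.
\end{proof}

To pass from generation to surjectivity, we use a fact of linear algebra that is familiar from the study of commutators in $p$-groups (cf.\ \cite{guralnick}).

\begin{lemma} \label{linear}
	Let $V$ and $Y$ be finite $\fp$-vector spaces with $\dim Y \le 3$. If the values of an alternating bilinear map $B \colon V \times V \to Y$ span $Y$, then $B$ is surjective.
\end{lemma}

\begin{proof}
	Let $y \in Y$ be nonzero. There are at most $p^2$ linear forms $\phi$ on $Y$ with $\phi(y) = 1$. For each, the alternating form $\phi \circ B$ is nonzero, so its radical has codimension at least $2$. The union of these radicals has at most $1 + p^2(|V|/p^2-1) < |V|$ elements. Choose $v$ outside of it. Then no $\phi$ with $\phi(y) = 1$ vanishes on the subspace $B(v,V)$, so this subspace contains $y$.
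\end{proof}

\begin{proof}[Proof of Theorem \ref{vandiver}]
	The index of $\mc{C}$ in $\mc{E}_F$ is the class number of the maximal real subfield of $F$ \cite[Theorem 8.2]{washington}, which is prime to $p$ by assumption. The $1-\zeta^a$ with $1 \le a \le (p-1)/2$ therefore span $\mc{E}_F/\mu_p\mc{E}_F^p$, and they form a basis by Dirichlet's unit theorem. The group $\Delta/\{\pm 1\}$ permutes this basis simply transitively, so every even $i$ lies in $J$. As $A_F = A_F^-$, the group $A_F \otimes \mu_p$ is the sum of its even eigenspaces. The first assertion now follows from Proposition \ref{eigen}.

	Under Vandiver's conjecture, the $p$-rank of $A_F$ equals $r$ \cite[Section 10.3]{washington}. The second assertion thus follows from Lemma \ref{linear} with $V = \mc{E}_F/\mc{E}_F^p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
	Every odd prime $p < 1000$ satisfies Vandiver's conjecture and has $r \le 3$; see \cite{wagstaff}, or the tables in \cite{washington}. Hence Theorem \ref{vandiver} applies.
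\end{proof}

\begin{remark}
	The least prime with $r > 3$ is $12613$, and Vandiver's conjecture is verified in \cite{wagstaff} up to $125000$. So the same proof gives surjectivity for all $p < 12613$.
\end{remark}

\section{Arbitrary primes} \label{general}

In this section, we prove Theorem \ref{all}. Without Vandiver's conjecture, we do not know that $J$ contains every even class. We shall show that $W$ contains the eigenspaces indexed by $J+J$, and that $J+J$ does contain every even class.

We use the transfer $N_{k'/k} \colon K_2(k') \to K_2(k)$ for finite extensions of number fields, and three of its standard properties \cite[Sections 7.1--7.4]{gs}. The first two are
\begin{equation} \label{transfer}
	N_{k'/k}\{a,b\} = \{a,N_{k'/k}b\}, \qquad
	\partial_v N_{k'/k} z = \prod_{v' \mid v} N_{k'_{v'}/k_v} \partial_{v'} z,
\end{equation}
for $a \in k^{\times}$, $b \in (k')^{\times}$, and $z \in K_2(k')$. The third is Weil reciprocity: for $Z$ in the Milnor $K$-group $K_3^M(F(x))$, we have
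\begin{equation} \label{weil}
	\sum_P N_{k_P/F} \partial_P Z = 0,
\end{equation}
where $P$ runs over the monic irreducible polynomials and $\infty$. Here, the residue map $\partial_P \colon K_3^M(F(x)) \to K_2(k_P)$ is determined by the rule $\partial_P\{f,g,h\} = \{\partial_P\{f,g\},\bar{h}\}$ for $h$ a unit at $P$.

Fix a prime $\ell \equiv 1 \bmod p$, set $L = F(\mu_{\ell})$, and write $N = N_{L/F}$. Let $\mc{C}_L$ be the group generated by the $1-a\xi$, with $a$ a primitive $p$th root of unity and $\xi$ a primitive $\ell$th root of unity. It is stable under $\Gal(L/F)$. Since
$$
	N(1-a\xi) = \frac{1-a^{\ell}}{1-a} = 1,
$$
it consists of units of norm $1$. Replacing each factor $1-a$ by $1-a\xi$, we see that every $u \in \mc{C}$ is congruent to some $\tilde{u} \in \mc{C}_L$ modulo all primes of $L$ above $\ell$.

\begin{lemma} \label{norms}
	For all $y, y' \in \mc{C}_L$, we have $N\{y,y'\} \in \mc{S}$.
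\end{lemma}

\begin{proof}
	We may assume that $y = 1-b\xi^j$ and $y' = 1-a\xi$, with $a$ and $b$ primitive $p$th roots of unity and $0 < j < \ell$. Run the Euclidean algorithm on the coprime polynomials $f_0 = x^{\ell}-1$ and $f_1 = 1-bx^j$. Every $f_i$ has the form $\pm(\alpha x^m-\beta)$ with $\alpha, \beta \in \mu_p$ and $m \ge 0$, since
	$$
		\alpha x^{qd+e} - \beta \equiv \alpha(\beta'/\alpha')^q x^e - \beta \pmod{\alpha' x^d - \beta'}.
	$$
	The group $\mc{C}$ contains $-\zeta = (1-\zeta)/(1-\zeta^{-1})$, and hence $\pm\mu_p$. So it contains the leading coefficients of the $f_i$ and their nonzero values on $\mu_p$.

	Apply \eqref{weil} to
	$$
		Z = \sum_{i=0}^{n-1} \{f_i,f_{i+1},1-ax\}.
	$$
	The polynomial $g_{\ell}$ is irreducible over $F$, with residue field $L$. By Lemma \ref{theta}a, the residue of $Z$ is $\{y,y'\}$ at $g_{\ell}$, is $\{1-b,1-a\} \in \mc{S}$ at $x-1$, and vanishes at all other finite places but $x-a^{-1}$. At that place, $f_0$ is a unit and $1-ax$ is a uniformizer. The pairs of terms removed in the proof of Lemma \ref{theta} again contribute nothing, as each sums to a symbol having an entry with residue $1$. The remaining terms contribute symbols $\{f_i(a^{-1}),f_{i+1}(a^{-1})\} \in \mc{S}$. At $\infty$, write each entry as a power of $\pi = 1/x$ times a unit, and use $\{\pi,\pi\} = \{\pi,-1\}$. The residue is then a combination of symbols in $-1$ and leading coefficients, so it too lies in $\mc{S}$. The lemma follows.
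\end{proof}

Fix a primitive root $t$ modulo $\ell$. For $\lambda \mid \ell$ and $w \in \mc{C}$, define $m_{\lambda}(w) \in \Z/(\ell-1)\Z$ by $w \equiv t^{m_{\lambda}(w)} \bmod \lambda$.

\begin{proposition} \label{twounits}
	For all $u, w \in \mc{C}$, we have
	$$
		\sum_{\lambda \mid \ell} m_{\lambda}(w)\, [\lambda] \otimes \leg{u}{\lambda} \in W.
	$$
\end{proposition}

\begin{proof}
	Let $\tau$ be the generator of $\Gal(L/F)$ with $\tau\xi = \xi^t$. By Hilbert's Theorem 90, we have $\tilde{w} = \tau\gamma/\gamma$ for some $\gamma \in L^{\times}$. Each $\tau^i\gamma/\gamma$ is a product of conjugates of $\tilde{w}$, so $\gamma^{\ell-1}/N\gamma \in \mc{C}_L$. By \eqref{transfer}, we have $N\{N\gamma,\tilde{u}\} = \{N\gamma,1\} = 0$. Lemma \ref{norms} therefore gives
	$$
		(\ell-1)N\{\gamma,\tilde{u}\} = N\{\gamma^{\ell-1}/N\gamma,\tilde{u}\} \in \mc{S}.
	$$

	We compute the tame symbols of $N\{\gamma,\tilde{u}\}$ using \eqref{transfer}. As $\tilde{w}$ is a unit, $\gamma$ has the same valuation $m$ at all primes of $L$ above a given $\lambda$. If $\lambda \nmid \ell$, then $\lambda$ is unramified in $L$, and the tame symbol is the residue of $(N\tilde{u})^m = 1$. If $\lambda \mid \ell$, then $\lambda$ is totally ramified in $L$, and the tame symbol is the residue of $u^m$. In this case, $1-\xi$ is a uniformizer at the prime $\mf{L}$ above $\lambda$, and $\tau$ acts trivially on the residue field. Hence
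	$$
		w \equiv \frac{\tau\gamma}{\gamma} \equiv \Bigl(\frac{1-\xi^t}{1-\xi}\Bigr)^m \equiv t^m \pmod{\mf{L}},
	$$
	so $m \equiv m_{\lambda}(w) \bmod \ell-1$. Now apply Lemma \ref{delta} to $z = \frac{\ell-1}{p}N\{\gamma,\tilde{u}\}$.
\end{proof}

\begin{corollary} \label{sum}
	If $i, j \in J$, then $W$ contains $(A_F \otimes \mu_p)^{(i+j)}$.
\end{corollary}

\begin{proof}
	Let $\lambda$ be any split prime, and apply Proposition \ref{twounits} to the prime $\ell$ below it, with $u = u_i$ and $w = u_j$. We have
	$$
		m_{\sigma\lambda}(u_j) = m_{\lambda}(\sigma^{-1}u_j) \equiv \omega(\sigma)^{-j}m_{\lambda}(u_j) \pmod{p}.
	$$
	With \eqref{conjugate}, this shows that $W$ contains
	$$
		m_{\lambda}(u_j)\, \epsilon_{i+j}\Bigl([\lambda] \otimes \leg{u_i}{\lambda}\Bigr).
	$$
	The factor $m_{\lambda}(u_j)$ is nonzero modulo $p$ whenever $\leg{u_j}{\lambda} \neq 1$, so Lemma \ref{cheb} finishes the proof.
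\end{proof}

It remains to see that $J$ is large. We use a well-known bound on the relative class number $h^-$ of $F$ (see \cite{metsankyla}), and we include its short proof.

\begin{lemma} \label{large}
	If $p \ge 5$, then $|J| > (p-1)/4$.
\end{lemma}

\begin{proof}
	The element $p \in \mc{C}$ shows that $0 \in J$. For even $i$ with $2 \le i \le p-3$, a classical result going back to Kummer states that the cyclotomic unit in the $\omega^i$-eigenspace is not a $p$th power if $p \nmid B_i$ \cite[Section 8.3]{washington}. Hence $|J| \ge (p-1)/2 - r$, and it suffices to show that $r < (p-1)/4$.

	We have $h^- = 2p\prod_{\chi}(-B_{1,\chi}/2)$, where $\chi$ runs over the $(p-1)/2$ odd characters modulo $p$. By the Kummer congruences, this formula implies that $p^r$ divides $h^-$ \cite[Section 5.3]{washington}. On the other hand, orthogonality of characters gives
	$$
		\sum_{\chi} |B_{1,\chi}|^2 = (p-1)\sum_{a=1}^{p-1}\Bigl(\frac{a}{p}-\frac{1}{2}\Bigr)^2 = \frac{(p-1)^2(p-2)}{12p},
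	$$
	so the mean of the $|B_{1,\chi}/2|^2$ is less than $p/24$. Comparing arithmetic and geometric means, we obtain
	$$
		p^r \le h^- < 2p\,(p/24)^{(p-1)/4} < p^{(p-1)/4},
	$$
	the last step holding for $p \ge 5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{all}]
	For $p = 3$, the group $A_F$ is trivial, so let $p \ge 5$. Let $k \in \Z/(p-1)\Z$ be even. By Lemma \ref{large}, each of $J$ and $k-J$ contains more than half of the $(p-1)/2$ even classes. The two sets therefore meet, which is to say that $k \in J+J$. By Corollary \ref{sum}, the group $W$ contains every even eigenspace of $A_F \otimes \mu_p$, and hence so does the span of $(\mc{C},\mc{C})$. The sum of these eigenspaces is $A_F^- \otimes \mu_p$.
\end{proof}

\end{document}
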